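\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Q}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Flat foci of analytic vector fields in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a real analytic vector field in the plane can have a focus whose return map is infinitely tangent to the identity. The stability of such a focus is not determined by any finite jet. We begin with an explicit example. We then turn to the reduction of singularities, and prove that a center shares its real reduction with a flat focus exactly when this reduction contains a semi-hyperbolic saddle. As an application, we obtain foci which are flat along every smooth analytic arc issued from the singular point, with a displacement as small as the inverse of any iterated exponential.
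\end{abstract}

\maketitle

\section{Introduction}

When the orbits of a planar analytic vector field turn around a singular point, the classical way to tell a center from a focus is to expand the first return map. If the linear part is non-degenerate or nilpotent, or if there is no characteristic direction, this map is analytic in a suitable parameter (see \cite{AI,IY,Mo}). A focus is then detected by a non-zero coefficient, and its stability depends only on a finite jet of the field. In general the return map has only an asymptotic expansion, introduced by Dulac \cite{Du}. Medvedeva proved that its leading term is linear on a suitable section \cite{Me1} and studied the dependence of its coefficients on the field \cite{Me2}. These generalised Poincar\'e--Lyapunov quantities remain a main tool in the degenerate center problem, see for instance \cite{GG,GGM}. Dulac took for granted that a return map with trivial expansion is the identity. Ilyashenko showed that this is correct for polycycles with hyperbolic vertices, and that it fails for a polycycle with two semi-hyperbolic vertices on a real analytic surface obtained by gluing \cite{Il1,Il2}. His example explains why the work of \'Ecalle \cite{Ec} and Ilyashenko \cite{Il3} on limit cycles requires exponentially small terms. A recent discussion, with more examples of polycycles, is given by Yeung \cite{Ye}.

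\vskip 5mm

The purpose of this paper is to decide whether the same failure can occur at a singular point, that is, whether there exist \emph{flat foci}. To our knowledge this was not known. The polycycles above do not answer the question: the polycycle obtained by blowing up a singular point runs along both sides of the real exceptional divisor, and the foliation must extend to a neighbourhood of the whole complex divisor. The question is tied to finite determinacy. By a theorem of Dumortier \cite{Dum}, an isolated analytic singular point with a characteristic orbit is topologically determined by a finite jet. In contrast, every jet of a flat focus is the jet of an attractor and also of a repeller (Proposition \ref{nojet}).

\vskip 5mm

We first give an explicit pencil of analytic vector fields which contains exactly one center, although on a generic ray all the Poincar\'e--Lyapunov quantities of all its members vanish (Theorem \ref{explicit}). The proof uses only a Laurent decomposition and the extension theorem of Hartogs.

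\vskip 5mm

We then determine where the phenomenon takes place. The reduction of a monodromic point has a depth, which is zero exactly when all its corners are hyperbolic. We prove that every center of positive depth can be turned into a flat focus without changing its real reduction (Theorem \ref{main}). So the hyperbolicity hypothesis in Ilyashenko's theorem cannot be weakened, even for singular points (Corollary \ref{dichotomy}). The idea of hiding an analytic germ between two exponential maps is the one of Ilyashenko's example. The technique of gluing foliated pieces and contracting the divisor is due to Lins Neto \cite{LN}. Here we insert a pair of complex conjugate singular points, which changes the real transition maps and leaves the self-intersections untouched.

Applied to suitable polynomial centers, this gives for each $k\geq1$ a focus whose displacement along every smooth analytic arc lies between $1/\exp_k(t^{-C})$ and $1/\exp_k(t^{-c})$, where $\exp_k$ is the $k$-th iterate of the exponential (Theorem \ref{allarcs}). No ray, in any analytic system of coordinates, yields a non-zero Poincar\'e--Lyapunov quantity for such a focus.

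None of the proofs relies on \cite{Ec} or \cite{Il3}. Our constructions are transcendental, and they do not decide whether a polynomial vector field can have a flat focus.

\section{Return maps and flatness}

We denote by $o$ the origin of $\R^2$ or $\C^2$, and by $r$ the distance to $o$. By a vector field we mean a germ at $o$ of a real analytic vector field on $\R^2$ having $o$ as an isolated real zero. For two positive functions, $F\asymp G$ means that $F/G$ and $G/F$ are bounded. We write $\log_k$ and $\exp_k$ for the $k$-th iterates of $\log$ and $\exp$.

\subsection{Monodromic points}

A \emph{half-branch} is a germ of an injective analytic arc $\gamma:[0,\varepsilon)\to\R^2$ with $\gamma(0)=o$. It is \emph{smooth} if $\gamma'(0)\neq0$.

\begin{defn}
A half-branch $\gamma$ is a \emph{section} of the vector field $X$ if the following holds.
\begin{enumerate}
\item The field $X$ is transverse to $\gamma$ at $\gamma(t)$ for small $t>0$.
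\item Given a neighbourhood $U$ of $o$, the orbit of any point close enough to $o$, and distinct from it, meets $\gamma$ in the future and in the past before leaving $U$. It makes one turn around $o$ between two consecutive meetings.
\end{enumerate}
The point $o$ is \emph{monodromic} if $X$ has a section.
\end{defn}

The orbit of $\gamma(t)$ first comes back to the section at a point $\gamma(P(t))$. The \emph{return map} $P$ is analytic with positive derivative for small $t>0$. We call $\delta(t)=t-P(t)$ the \emph{displacement}. The point $o$ is a center if $\delta=0$, a stable focus if $\delta>0$ and an unstable focus if $\delta<0$.

\begin{defn}
A focus is \emph{flat along} a section if its displacement is $O(t^N)$ for every integer $N$. A \emph{flat focus} is a focus which is flat along some section.
\end{defn}

In other words, the Dulac series of the return map on that section is reduced to $t$.

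\subsection{Finite determinacy}

Here are the questions that we address.

\begin{Q}\label{ques}\leavevmode
\begin{enumerate}
\item Does there exist a flat focus? Can a focus be flat along every smooth half-branch?
\item Is the stability of a focus always determined by a finite jet of the vector field?
\end{enumerate}
\end{Q}

A single flat focus is enough to answer the second one in the negative.

\begin{prop}\label{nojet}
Assume that $X$ has a flat focus at $o$, and let $N\geq1$. There are two polynomial vector fields with the same $N$-jet as $X$, such that $o$ is asymptotically stable for the first one, and asymptotically stable in negative time for the second one.
\end{prop}

\begin{proof}
Let $\gamma$ be a section along which the focus is flat, let $T(t)$ be the return time of $\gamma(t)$, and let $\varphi^\tau$ be the flow of $X$. The angular velocity is bounded since $|X|=O(r)$. After multiplying $X$ by a positive constant, we may therefore assume $T>1$. Choose a smooth function $\chi:\R\to[0,1]$ which is $0$ near $0$ and $1$ on $[1,+\infty)$, and set
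$$c_t(\tau)=\varphi^\tau\big(\gamma(P(t)+\chi(\tau)\delta(t))\big),\qquad 0\leq\tau\leq T(t).$$
Each $c_t$ is a smooth closed curve. For fixed $\tau$, the map $t\mapsto(1-\chi(\tau))P(t)+\chi(\tau)t$ has positive derivative, so these curves foliate a punctured neighbourhood of $o$. The function $V$ equal to $t$ on $c_t$ is smooth and positive, has no critical point, and tends to $0$ at $o$.

For $\tau\geq1$ the velocity of $c_t$ is $X$. For $\tau\leq1$ it is $X+O(|\delta(t)|)$, while $|c_t(\tau)|\asymp|\gamma(t)|$ is comparable to a power of $t$. Hence the level curves of $V$ are tangent to a field $X'$ such that $X'-X=O(r^M)$ for every $M$.

By the \L ojasiewicz inequality, $|X|\geq r^L$ near $o$ for some integer $L$. Let $X^\perp$ be the field $X$ rotated by a right angle, and let $Y_\pm$ be the Taylor polynomial of degree $2N+L$ of $X\pm r^{2N}X^\perp$. Then $Y_\pm$ has the same $N$-jet as $X$, and
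$$\det(X',Y_\pm)=\pm r^{2N}|X|^2\,(1+O(r)).$$
So $dV(Y_+)$ and $dV(Y_-)$ have constant and opposite signs on a punctured disc. Lyapunov's theorem gives the conclusion.
\end{proof}

\section{An explicit flat focus}

In this section we put
$$\rho=x^2+y^2,\qquad s=\frac{xy}{\rho^2}=\frac{\sin2\theta}{2r^2},$$
where $(r,\theta)$ are polar coordinates. The function $e^{s^2}/\rho$ is a first integral of a polynomial center; first integrals of this exponential kind are classical for degenerate centers. We are going to give it an additive period, while keeping its differential equal to $e^{s^2}$ times a meromorphic form.

\begin{thm}\label{explicit}
There is a pencil of vector fields $X_\lambda$, affine in $\lambda\in\R$, for which every ray is a section. The origin is a stable focus for $\lambda>0$, a center for $\lambda=0$ and an unstable focus for $\lambda<0$. If $\lambda\neq0$ and $\sin2\theta\neq0$, the displacement along the ray of angle $\theta$ satisfies
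$$\delta(r)\sim\frac{2\pi\lambda\,r^7}{\sin^22\theta}\,\exp\left(-\frac{\sin^22\theta}{4r^4}\right).$$
\end{thm}

\subsection{Construction}

Regard first $s$ as a complex variable. The function $\arctan(1/s)$ is holomorphic for $|s|>1$, and we have a Laurent decomposition with real coefficients
\begin{equation}\label{laurent}
e^{-s^2}\arctan(1/s)=g(s)+c(s),\qquad c(s)=\sum_{n\geq1}c_ns^{-n},
\end{equation}
where $g$ is entire and $c_n=O(2^n)$. We use \eqref{laurent} to define $c(s)$ for all real $s\neq0$. The functions $c(s)$ and $sc'(s)$ are bounded on $\R\setminus\{0\}$. The function
$$b=c'+2sc=-\frac{e^{-s^2}}{1+s^2}-g'-2sg$$
is bounded at infinity, and $b+e/(1+s^2)$ is entire. Hence $b=2c_1-e/(1+s^2)$ is rational.

We now split $c(s)$ as a function of $x$ and $y$. Set $p=x^3/y$, $q=y^3/x$ and
\begin{align*}
A&=\sum_{n\geq1}c_n\sum_{j=0}^n\binom{2n}{n+j}p^j(xy)^{n-j},\\
B&=\sum_{n\geq1}c_n\sum_{j=1}^n\binom{2n}{n+j}q^j(xy)^{n-j}.
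\end{align*}
Let $\Delta^*\subset\C^2$ be the bidisc $|x|,|y|<1/4$ deprived of $o$. It is covered by its open subsets
$$U_1=\{16|x|^3<|y|\},\qquad U_2=\{16|y|^3<|x|\}.$$
The $n$-th term of $A$ is homogeneous of degree $2n$, and is $O(2^{-n})$ on $U_1$. So $A$ is holomorphic on $U_1$, and both $A$ and $RA$ are bounded there, where $R=x\partial_x+y\partial_y$. The same is true for $B$ on $U_2$. On $U_1\cap U_2$ we have $|1/s|=|p+2xy+q|<1/4$, and the binomial expansion of $s^{-n}=(x^2+y^2)^{2n}/(xy)^n$ gives
\begin{equation}\label{split}
A+B=c(s).
\end{equation}

Write $\nabla f=e^{-s^2}d(e^{s^2}f)=df+2sf\,ds$. By \eqref{split}, the formulas
$$\eta=\nabla A\ \text{ on }U_1,\qquad\eta=b(s)\,ds-\nabla B\ \text{ on }U_2$$
define a meromorphic $1$-form on $\Delta^*$. The form
$$\omega_\lambda=\rho^6(\rho^4+x^2y^2)\big(\nabla(1/\rho)+\lambda\eta\big)$$
is holomorphic on $\Delta^*$. By the theorem of Hartogs it is holomorphic at $o$, and it is real on $\R^2$. Writing $\omega_\lambda=F\,dx+G\,dy$, we define
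$$X_\lambda=G\,\partial_x-F\,\partial_y.$$

\subsection{The return map}

\begin{proof}[Proof of Theorem \ref{explicit}]
We work at the real points of $\Delta^*$. Outside the axis $y=0$, let $C$ be the analytic function equal to $A$ on $U_1$ and to $c(s)-B$ on $U_2$. Both $C$ and $RC$ are bounded, and $\nabla C=\eta$. So the function
$$I=e^{s^2}\left(\frac1\rho+\lambda C\right)=\frac{e^{s^2}}{\rho}\,(1+O(\rho))$$
is a first integral of $X_\lambda$ on each side of this axis. It is large if and only if $\rho$ is small. Since $Rs=-2s$, we get
\begin{equation}\label{radial}
e^{-s^2}RI=-\frac2\rho+\lambda RC-4s^2\left(\frac1\rho+\lambda C\right)=-\frac{2+4s^2}{\rho}\,(1+O(\rho)).
\end{equation}
The left-hand side is the value of $\nabla(1/\rho)+\lambda\eta$ on $R$, so the estimate extends to the axis by continuity. Thus $\omega_\lambda(R)<0$ on a punctured disc, which says that the angular velocity of $X_\lambda$ is positive there.

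Near a point of the axis $y=0$ other than $o$, the function $I$ is the sum of $\lambda\arctan(1/s)$ and of an analytic function. When an orbit crosses either half of this axis, $s$ passes from negative to positive values, so $I$ jumps by $\lambda\pi$. In particular the variation of $I$ during one turn is bounded. An orbit starting near $o$ therefore stays in a small compact annulus until it has made a full turn, in either direction of time. So every ray is a section.

On a ray which is not contained in the axis $y=0$, the function $I$ decreases strictly with $r$ by \eqref{radial}, and
$$I(P(r))=I(r)+2\pi\lambda.$$
Hence $\delta$ has the sign of $\lambda$, and $\delta(r)=-2\pi\lambda/I'(\xi)$ for some $\xi$ between $r$ and $P(r)$. Assume $\sin2\theta\neq0$. Then
$$I(r)\sim r^{-2}\exp\left(\frac{\sin^22\theta}{4r^4}\right),\qquad -\frac{I'(r)}{I(r)}\sim\frac{\sin^22\theta}{r^5}.$$
From $I(\xi)\sim I(r)$ we deduce $\xi\sim r$, then $I'(\xi)\sim I'(r)$, and the announced formula follows.
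\end{proof}

\begin{rem}\leavevmode
\begin{enumerate}
\item After dividing $X_\lambda$ by the greatest common divisor of its components, its zero is also isolated in $\C^2$.
\item On the $y$-axis we have $I=1/r^2$, so that $\delta(r)\sim\pi\lambda r^3$. Flatness thus depends on the section. We remove such exceptional rays in Theorem \ref{allarcs}.
\end{enumerate}
\end{rem}

\section{The depth of a monodromic point}

\subsection{Reductions}

Let $\sigma:M\to(\C^2,o)$ be a non-empty sequence of blowings-up at real points lying over $o$. The components of $E=\sigma^{-1}(o)$ are real projective lines forming a tree, and their intersection points are called \emph{corners}. A vector field $X$ induces on $M$ a holomorphic foliation $\F$ with isolated singular points.

\begin{defn}\label{reduction}
We say that $\sigma$ is a \emph{reduction} of $X$ if the following holds.
\begin{enumerate}
\item The divisor $E$ is invariant, and $\F$ is regular at every real point of $E$ which is not a corner.
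\item At each corner, there are real analytic coordinates $(u,w)$ in which $E=\{uw=0\}$ and $\F$ is generated by
\begin{equation}\label{corner}
-u^{\nu+1}f(u,w)\,\partial_u+w\,\partial_w,\qquad f(0,0)>0,\quad\nu\geq0\text{ even}.
\end{equation}
\end{enumerate}
The corner is \emph{hyperbolic} if $\nu=0$, and \emph{semi-hyperbolic} otherwise. Reductions of two vector fields are \emph{equivalent} if there is a bijection between their components which preserves incidences and self-intersections, and if the pairs $(\F,E)$ at corresponding corners are real analytically conjugate.
\end{defn}

No condition is imposed at the non-real points. Every monodromic point has a reduction, by the theorem of reduction of singularities, the absence of characteristic orbits and Dulac's preliminary normal form (see \cite{Dum,IY}).

Conversely, assume that $X$ has a reduction. Cut along $E$ the real part of the preimage of a small disc. We get an annulus whose inner boundary is a closed chain of regular arcs and saddle sectors, and the nearby orbits follow this chain. So $o$ is monodromic. Call \emph{half-transversal} a real analytic arc in $M$, parametrised by $t\geq0$, which starts transversally to $E$ at a point which is not a corner. An orbit near $o$ meets each half-transversal once in each turn. The image of a half-transversal by $\sigma$ is thus a section, and we do not distinguish between the two.

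\begin{defn}
The \emph{depth} of the components of $E$ is the unique function with minimum $0$ such that, at each corner \eqref{corner}, the depth of $\{w=0\}$ is equal to that of $\{u=0\}$ if $\nu=0$, and exceeds it by one if $\nu>0$. The depth of a half-transversal is the depth of the component where it starts. The depth of the reduction is the largest depth of a component.
\end{defn}

This makes sense because the components form a tree. The same count of exponential and logarithmic passages is customary for polycycles \cite{Il3,Ye}.

\subsection{Correspondence maps}

For an increasing diffeomorphism $D$ between two intervals of the form $(0,\varepsilon)$, we set $\Lambda_D(t)=tD'(t)/D(t)$. This is the derivative of $\log D$ with respect to $\log t$, so it obeys the chain rule. The next estimate is standard, and we include its short proof.

\begin{lem}\label{dulac}
Consider the field \eqref{corner} and a small $\varepsilon>0$. For $0<t<\varepsilon$, the leaf through $(t,\varepsilon)$ meets the line $u=\varepsilon$ at a point $(\varepsilon,D(t))$, and $\Lambda_D(t)\asymp t^{-\nu}$. Consequently, as $t\to0$,
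$$\log\frac1{D(t)}\asymp\log\frac1t\quad\text{if }\nu=0,\qquad\log_2\frac1{D(t)}\asymp\log\frac1t\quad\text{if }\nu>0.$$
\end{lem}

\begin{proof}
Along the leaf, $\tau=\log w$ is a decreasing function of $u\in[t,\varepsilon]$, which solves
$$\frac{d\tau}{du}=-\frac1{u^{\nu+1}f(u,e^\tau)},\qquad\tau(t)=\log\varepsilon.$$
The variational equation gives
$$\frac{D'(t)}{D(t)}=\frac1{t^{\nu+1}f(t,\varepsilon)}\exp\int_t^\varepsilon\frac{w\,\partial_wf}{u^{\nu+1}f^2}\,du.$$
Taking $w$ as the variable along the leaf, the integral becomes $\int_{D(t)}^\varepsilon(\partial_wf/f)\,dw$, which is bounded. This proves the first assertion, and the second follows by integration.
\end{proof}

Assume now that $X$ has a center. Each small orbit is closed and meets each half-transversal once. So the orbits define a \emph{correspondence map} between any two half-transversals.

\begin{prop}\label{size}
Consider a reduction of depth $h$ of a center. Let $D$ be the correspondence map from a half-transversal of depth $j$ to a half-transversal of depth $j'$. As $t\to0$:
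\begin{enumerate}
\item $\log_{j'+1}(1/D(t))\asymp\log_{j+1}(1/t)$;
\item if $j<j'=h$, then $\log t$ and $\log\Lambda_D(t)$ are negligible with respect to $\log D(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $D$ is a finite composition of germs of analytic diffeomorphisms of $(\R,0)$, of maps as in Lemma \ref{dulac}, and of their inverses. For functions tending to $+\infty$, the relation $F\asymp G$ implies $\log F\asymp\log G$. So the first assertion holds for each factor, and hence for $D$.

Assume $j<j'=h$ and set $L=\log_{j+1}(1/t)$. Let $d(t)$ be the parameter at which the orbit meets some half-transversal of depth less than $h$. By the first assertion, there are constants $c,C>0$ such that
$$\log\frac1{d(t)}\leq\exp_{h-1}(CL),\qquad\log\frac1{D(t)}\geq\exp_{h-1}(e^{cL}).$$
So $\log d(t)$ is negligible with respect to $\log D(t)$. This applies to $d(t)=t$. Moreover, by Lemma \ref{dulac} and the chain rule, $\Lambda_D$ is comparable to a finite product of powers of such functions $d$. Indeed, each passage near a semi-hyperbolic corner contributes $d^{\pm\nu}$, where $d$ is measured on the less deep of its two components, and the other factors contribute terms comparable to $1$.
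\end{proof}

\subsection{Polynomial centers of any depth}

The pull-back by $\sigma$ of the maximal ideal of $o$ is the ideal of a divisor $\sum m_lE_l$, where $m_l\geq1$ is called the \emph{multiplicity} of the component $E_l$. The first component has multiplicity one, and the multiplicity of each later component is the sum of those of the components through its center. If $\tilde\gamma$ is the lift of a half-branch $\gamma$, the order of $\gamma$ at $0$ is $\sum m_l\,(\tilde\gamma\cdot E_l)$. Hence a smooth half-branch lifts to a half-transversal which starts on a component of multiplicity one.

\begin{prop}\label{centers}
For each $k\geq1$, there is a polynomial vector field with a center at $o$ and a reduction of depth $k$, in which all the components of multiplicity one have depth $0$.
\end{prop}

\begin{proof}
Set $n=2k+2$, and define vectors $v_l=(p_l,q_l)$ by
$$v_0=(1,0),\quad v_1=(1,1),\quad v_l=(n+1-l,\,n+2-l)\ \text{ for }2\leq l\leq n+1.$$
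We have $\det(v_l,v_{l+1})=1$, and $\det(v_l,v_j)>0$ for $l<j$. Let $\sigma$ be the corresponding toric sequence of blowings-up, which creates the rays $(1,1),(1,2),(2,3),\ldots,(n-1,n)$ in this order. For $0\leq l\leq n$, its $l$-th chart is
$$x=u^{p_l}w^{p_{l+1}},\qquad y=u^{q_l}w^{q_{l+1}}.$$
In this chart we set $E_l=\{u=0\}$ and $E_{l+1}=\{w=0\}$. The divisor $E$ is the chain $E_1,\ldots,E_n$, while $E_0$ and $E_{n+1}$ are the strict transforms of the axes. The multiplicity of $E_l$ is $p_l$, which is $1$ only for $l=1$ and $l=n$.

Introduce the monomials
$$t_l=x^{q_l}y^{-p_l},\qquad\mu_l=x^{q_1+\cdots+q_l}\,y^{p_{l+1}+\cdots+p_n},$$
so that $\mu_l=t_l\mu_{l-1}$. In the $l$-th chart we have $t_j=u^{\det(v_l,v_j)}w^{\det(v_{l+1},v_j)}$. Hence $\mu_{l+1}/\mu_l=u$ and $\mu_{l-1}/\mu_l=w$, and $\mu_j/\mu_l$ is divisible by $uw$ when $|j-l|\geq2$. Define
$$(\alpha_l,\beta_l)=\begin{cases}
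(1,0)&\text{if }1\leq l\leq k\text{ or }l=n,\\
(1,1)&\text{if }l=k+1,\\
(0,1)&\text{if }k+2\leq l\leq n-1\text{ or }l=0,
\end{cases}$$
and
$$\omega=\sum_{l=0}^n\mu_l^2\,\xi_l,\qquad\xi_l=\alpha_l\frac{dt_{l+1}}{t_{l+1}}-\beta_l\frac{dt_l}{t_l}.$$
The form $\omega$ is polynomial, since $\xi_0=dy/y$, $\xi_n=dx/x$, and $xy$ divides $\mu_l$ for $0<l<n$. Let $X$ be the polynomial field such that $\iota_X(dx\wedge dy)=\omega$.

The residues of $\xi_l$ along $E_l$ and $E_{l+1}$ are $\alpha_l$ and $\beta_l$. So in the $l$-th chart
$$\sigma^*\omega=\mu_l^2\left(a\,\frac{du}u+b\,\frac{dw}w\right),$$
where $a$ and $b$ are polynomials in $u^2$ and $w^2$ such that
$$a(0,w)=\alpha_l+\beta_{l-1}w^2,\qquad b(u,0)=\beta_l+\alpha_{l+1}u^2,$$
with the convention $\beta_{-1}=\alpha_{n+1}=0$.

For $l=0$, the polynomial $a$ is divisible by $u^2$ and $b(u,0)=1+u^2$. So $\F$ is regular and tangent to $E_1$ at all the real points of $E_1$ in this chart. The same holds for $E_n$ when $l=n$. For $0<l<n$, the foliation is tangent to $Z=-bu\,\partial_u+aw\,\partial_w$. Since $\alpha_l+\beta_{l-1}>0$ and $\beta_l+\alpha_{l+1}>0$, the only real zero of $Z$ on $E$ is the corner.

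For $l=k+1$, the field $Z/a$ has the form \eqref{corner} with $\nu=0$. For $1\leq l\leq k$, we can write $b/a=u^2f_1(u,w)+wf_2(w)$ with $f_1(0,0)=1$. Replacing $u$ by $u\exp\int_0^wf_2$ puts $Z/a$ in the form \eqref{corner} with $\nu=2$. For $k+2\leq l\leq n-1$, the same argument applies to $-Z/b$ after exchanging $u$ and $w$. It follows that $o$ is an isolated real zero of $X$, that $\sigma$ is a reduction, and that the depths of $E_1,\ldots,E_n$ are
$$0,1,\ldots,k,k,\ldots,1,0.$$
In particular $o$ is monodromic. Since $\omega$ is invariant under $y\mapsto-y$, an orbit which meets the $x$-axis twice is closed, and $o$ is a center.
\end{proof}

\begin{ex}
For $k=1$, the form $\omega$ is
$$(4xy^{12}-x^9y^6-3x^{15}y^2+x^{19})\,dx+(y^{13}-3x^2y^{11}+x^{10}y^5+2x^{16}y)\,dy.$$
\end{ex}

\section{From centers to flat foci}

\subsection{Surgery on the exceptional divisor}

We can now state the general existence result.

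\begin{thm}\label{main}
Let $X_0$ be a vector field with a center at $o$ and a reduction of depth $h\geq1$. There is a vector field $X$ with a stable focus at $o$, an isolated zero in $\C^2$ and an equivalent reduction, which is flat along every half-transversal of depth $j<h$. More precisely, the displacement along such a half-transversal satisfies
$$\log_{h+1}\frac1{\delta(t)}\asymp\log_{j+1}\frac1t.$$
\end{thm}

The construction is contained in the following lemma. We fix a component $E_*$ of depth $h$ in the reduction $\sigma:M\to(\C^2,o)$ of $X_0$.

\begin{lem}\label{surgery}
There are an integer $m\in\{1,2\}$ and a vector field $X$, with an isolated zero in $\C^2$ and a reduction equivalent to $\sigma$, with the following properties.
\begin{enumerate}
\item Corresponding components have the same multiplicity, and the two foliated surfaces are identified near the components other than $E_*$.
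\item On a half-transversal $\Sigma$ which does not start on $E_*$, the return map of $X$ is
$$P=(D_2^{-1}\circ\phi\circ D_2)\circ(D_1^{-1}\circ\phi\circ D_1),\qquad\phi(z)=\frac z{(1+\pi z^m)^{1/m}},$$
where $D_1$ and $D_2$ are correspondence maps of $X_0$ from $\Sigma$ to half-transversals starting on $E_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a generic real point of $E_*$, choose holomorphic coordinates $(s,z)$, real on the real part of $M$, in which $E=\{z=0\}$ and $\F$ is given by $dz=0$. The lift of $X_0$ is then $z^\ell H\partial_s$, where $\ell$ is an integer and $H$ is a unit. After rescaling, we may assume that this holds on a neighbourhood of the bidisc $|s|\leq3$, $|z|\leq1$, and that $H>0$ at the real points. Let $m\in\{1,2\}$ have the parity of $\ell$.

\vskip 2mm\noindent{\it The new surface.}
Let $K=\{|s|\leq2,\ |z|\leq1\}\subset M$. For a small $\varepsilon>0$, let $W$ be the bidisc $|s|<3$, $|\zeta|<\varepsilon$. We glue the part $2<|s|<3$ of $W$ to $M\setminus K$ by the open embedding $(s,\zeta)\mapsto(s,z)$, where
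\begin{equation}\label{glue}
z=\zeta\,\big(1+\zeta^m\arctan(1/s)\big)^{-1/m}.
\end{equation}
This map extends continuously to $|s|=2$, where it takes its values in $K$. So its graph is closed in $W\times(M\setminus K)$, and the resulting complex surface $M'$ is Hausdorff. Since \eqref{glue} commutes with complex conjugation, $M'$ has an antiholomorphic involution.

Formula \eqref{glue} gives $z^{-m}=\zeta^{-m}+\arctan(1/s)$. The equation $dz=0$ therefore becomes
\begin{equation}\label{plug}
m(1+s^2)\,d\zeta+\zeta^{m+1}\,ds=0.
\end{equation}
This equation makes sense on the whole of $W$, so $\F$ extends from $M\setminus K$ to a foliation $\F'$ on $M'$. Its only singular points in $W$ are the non-real points $(\pm i,0)$. The set $E\setminus K$ and the disc $\{\zeta=0\}$ form an invariant divisor $E'$, isomorphic to $E$. We have $dz=d\zeta$ along the annulus where they are glued. Hence corresponding components of $E$ and $E'$ have isomorphic normal bundles, and the same self-intersection.

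\vskip 2mm\noindent{\it The real leaves.}
On a real leaf of \eqref{plug} close to $\zeta=0$, the function $\zeta^{-m}-\arctan s$ has a constant value $\kappa$. So $z^{-m}=\kappa-\pi/2$ for $s<-2$, and $z^{-m}=\kappa+\pi/2$ for $s>2$. The orientation given by $X_0$ extends to these leaves: $s$ increases on the side $z>0$, and $(-1)^\ell s$ increases on the side $z<0$. As $\ell+m$ is even, on both sides a passage through $W$ increases $|z|^{-m}$ by $\pi$. In other words, it replaces $|z|$ by $\phi(|z|)$.

A closed orbit of $X_0$ near $o$ crosses $K$ twice, once on each side of $E_*$. A real leaf of $\F'$ follows the closed orbits of $X_0$, except that it changes orbit at these two places. This gives the formula for $P$. Here $D_1$ and $D_2$ are the correspondence maps from $\Sigma$ to the two halves of $\{s=0\}$, parametrised by $|z|$ and taken in the order in which they are met.

\vskip 2mm\noindent{\it The contraction.}
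In a smooth complex surface, a smooth rational curve of self-intersection $-1$ is the exceptional curve of the blowing-up of a point of a smooth surface (the criterion of Castelnuovo and Grauert, see \cite[III.4]{BHPV}). Since $E$ and $E'$ have the same incidences and self-intersections, we can contract the components of $E'$ in the same order as $\sigma$ contracts those of $E$. We obtain a smooth germ of surface, and the multiplicities are the same as for $\sigma$. Each component is stable under the antiholomorphic involution, which therefore descends at each step. An antiholomorphic involution is the usual conjugation in suitable coordinates at a fixed point. So, near $E'$, we get a sequence $\sigma':M'\to(\C^2,o)$ of blowings-up at real points.

The slope of the image of $\F'$ is a meromorphic function on a punctured ball of $\C^2$. By Levi's extension theorem it is meromorphic at $o$. It commutes with conjugation, so it is a quotient $G/F$ of two coprime real analytic germs. Set $X=F\partial_x+G\partial_y$. This field has no zero on a punctured ball of $\C^2$, and it induces $\F'$. It vanishes at $o$ because its real orbits turn around $o$. We choose its sign according to the orientation above. Then $\sigma'$ is a reduction of $X$ with the required properties.
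\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be given by Lemma \ref{surgery}, and let $\Sigma$ be a half-transversal of depth $j<h$. Let $D$ be one of the maps $D_1$, $D_2$, and set $t'=D^{-1}(\phi(D(t)))$. We have $t'<t$ and
$$\log\frac{D(t)}{D(t')}=\frac1m\log\big(1+\pi D(t)^m\big)\asymp D(t)^m.$$
By the mean value theorem, the left-hand side is $\Lambda_D(\xi)\log(t/t')$ for some $\xi\in[t',t]$, and $D(\xi)\sim D(t)$. Proposition \ref{size}.(2) gives $\log(t/t')=D(t)^{m+o(1)}$. In particular $t'\sim t$, and $t-t'\sim t\log(t/t')$. Using Proposition \ref{size}.(2) once more, we obtain
$$\log\frac1{t-t'}\sim m\log\frac1{D(t)},$$
and $t-t'=O(t^N)$ for every $N$. By Proposition \ref{size}.(1),
$$\log_{h+1}\frac1{t-t'}\asymp\log_{j+1}\frac1t.$$
The displacement $\delta(t)$ is the sum of two positive terms of this kind, the second one being evaluated at a point equivalent to $t$. So it is positive and flat, and it satisfies the same estimate.
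\end{proof}

\subsection{Consequences}

Ilyashenko proved that if all the vertices of an analytic polycycle are hyperbolic saddles, and if its return map on an analytic transversal differs from the identity by a flat function, then this map is the identity (\cite{Il1,Il2}, see also \cite[\S24]{IY}). Together with Theorem \ref{main}, this gives an exact criterion.

\begin{cor}\label{dichotomy}
For a reduction of a center, the following conditions are equivalent.
\begin{enumerate}
\item One of the corners is semi-hyperbolic.
\item There is a focus with an equivalent reduction which is flat along some half-transversal.
\end{enumerate}
\end{cor}

We end by completing the answer to Question \ref{ques}.

\begin{thm}\label{allarcs}
For each $k\geq1$, there is a real analytic vector field with a stable focus at $o$ and an isolated zero in $\C^2$, which has the following properties.
\begin{enumerate}
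\item Every smooth half-branch is a section, and there are constants $c,C>0$ such that the displacement along it satisfies, for small $t>0$,
$$\frac1{\exp_k(t^{-C})}\leq\delta(t)\leq\frac1{\exp_k(t^{-c})}.$$
\item Each of its finite jets is the jet of a polynomial vector field for which $o$ is a repeller.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{main} to the center of Proposition \ref{centers}. The surgery preserves depths and multiplicities, so every smooth half-branch lifts to a half-transversal of depth $0$. Along it we have $\log_{k+1}(1/\delta(t))\asymp\log(1/t)$, which is the first assertion. The second one is given by Proposition \ref{nojet}.
\end{proof}

\begin{rem}
On a half-transversal $\{s=\mathrm{const}\}$ next to the place of the surgery, the displacement is at least $t-\phi(t)$, so it is not flat. In Theorem \ref{allarcs} this half-transversal is the lift of a singular half-branch. The smoothness assumption in the first assertion therefore cannot be removed.
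\end{rem}

\end{document}
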